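\documentclass{article}
\usepackage[a4paper,textwidth=15cm,textheight=21.5cm,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\begin{document}
\title{Asymptotic Geometry of Noncollapsed Steady Solitons\\ in All Dimensions}
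\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the scalar curvature at infinity of $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature and positive Ricci curvature. The dimension $n$ is arbitrary, and nothing is assumed about symmetry, critical points or the asymptotic shrinker. We prove that the asymptotic cone is a Euclidean convex cone, and that it determines the upper limit of the scalar curvature in every direction. Its dimension is at most the number of irreducible compact factors of some asymptotic shrinker, hence at most $n/3$, and this is sharp. If every asymptotic shrinker has only one compact factor, the scalar curvature decays at a polynomial rate. The results on the cone also hold for Perelman's $\kappa$-solutions.
\end{abstract}

\section{Introduction}
A complete manifold $(M^n,g)$ with a function $f$ is a steady gradient Ricci soliton if
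$$\Ric+\nabla^2f=0.$$
If $\Phi_t$ is the flow of $\nabla f$, then $g(t)=\Phi_t^*g$ is an eternal Ricci flow, called the canonical flow. Steady solitons occur as singularity models, and those that do are $\kappa$-noncollapsed \cite{Per02}. A basic question is whether their curvature decays at infinity and, if it does not, where it persists.

In dimension three, the only nonflat noncollapsed steady soliton is the Bryant soliton \cite{Bre13}. Lai's three-dimensional flying wings are collapsed. Their asymptotic cones are planar sectors, and their scalar curvature tends along two edges to a positive limit determined by the angle \cite{Lai24,Lai25}. For $n\geq4$ there are noncollapsed, positively curved examples other than the Bryant soliton \cite{Lai24,CLL25}.

Hebbar and \v{S}e\v{s}um \cite{HS26} considered noncollapsed four-dimensional solitons with $\sec\geq0$, $\Ric>0$, a critical point of $f$, and tangent flow $\sph^2\times\R^2$ at infinity. They found two integral curves, with union $\Gamma$, such that
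\begin{equation}\label{eq:HS}
R(x)\leq C/d(x,\Gamma).
\end{equation}
They also showed that $R\to0$ at infinity exactly when the asymptotic cone is a ray. Dimension four has since been settled. Fang \cite{Fan26a} proved $O(3)$-symmetry under positive curvature operator, and Han, Hebbar and \v{S}e\v{s}um \cite{HHS26} proved decay under $\mathbb Z_2\times O(3)$-symmetry. Deng \cite{Den26} classified the solitons and obtained the sharp bound $R\leq Cr^{-1}\log r$; see also \cite{Fan26b}. Li, Qu, Song and Wu \cite{LQSW26} showed that the asymptotic cone of a noncompact four-dimensional $\kappa$-solution with tangent flow $\sph^2\times\R^2$ is a ray or splits off a line.

In higher dimensions, Xiao \cite{Xia26} proved the sharp bound for $O(n-1)$-symmetric solitons with tangent flow $\sph^{n-2}\times\R^2$, and announced that the symmetry assumption can be removed. All these results rest on the explicit form of a round cylinder. For $n\geq5$ and $\sec\geq0$, the possible asymptotic shrinkers are not classified and are not known to be unique. Moreover, decay can fail, as it does on a product of two Bryant solitons. We treat this general situation.

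\subsection{Setting}
Let $(M^n,g,f)$ be a complete steady gradient Ricci soliton.

\noindent\textbf{Assumptions.}
\begin{enumerate}[label=({\bf A\arabic*})]
\item $\sec\geq0$ and $\Ric>0$ on $M$.
\item The canonical flow is $\kappa$-noncollapsed on all scales.
\end{enumerate}
We normalize so that $R+|\nabla f|^2=1$, fix any $o\in M$, and write $r=d(o,\cdot)$. An \emph{asymptotic shrinker} is a blow-down limit of the canonical flow in Perelman's sense (Lemma~\ref{lem:Per}). A unit vector $v$ of the asymptotic cone is represented by a ray $\sigma_v$ from $o$. We write $x\to v$ if $r(x)\to\infty$ and $d(x,\sigma_v(r(x)))=o(r(x))$.

\subsection{Main Results}
\begin{theorem}\label{thm:main}
Let $(M^n,g,f)$ satisfy \textup{(A1)} and \textup{(A2)}.
\begin{enumerate}[(1)]
\item Every asymptotic shrinker is a product $N_1\times\dots\times N_p\times\R^k$ with $p,k\geq1$, where the $N_j$ are compact, simply connected, irreducible shrinkers.
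\item The asymptotic cone is isometric to a closed convex cone $\cC\subset\R^m$ that has nonempty interior and contains no line. Some asymptotic shrinker satisfies $m\leq\min(p,k)$. In particular,
$$m\leq n/3.$$
\item There is a unit vector $\xi\in\cC$ such that, for every unit vector $v\in\cC$,
\begin{equation}\label{eq:formula}
\limsup_{x\to v}R(x)=\dist(-\xi,T_v\cC)^2,
\end{equation}
where $T_v\cC$ is the tangent cone of $\cC$ at $v$. Moreover, $R\to0$ at infinity if and only if $m=1$.
\end{enumerate}
\end{theorem}

Thus curvature can persist only in the directions of $\p\cC$, which takes the place of the edges in \eqref{eq:HS}. A product of $m$ Bryant solitons of dimensions at least three satisfies (A1) and (A2), and its cone is $[0,\infty)^m$. Hence the possible dimensions of the cone are exactly the integers $1\leq m\leq n/3$. The three-dimensional flying wings show that (A2) is needed.

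The next theorem gives a rate. On an asymptotic shrinker normalized by $\Ric+\nabla^2\ell=g/2$, let $\mathcal L=\Delta-\nabla_{\nabla\ell}+2\Rm$ act on symmetric $2$-tensors in $L^2(e^{-\ell})$. It satisfies $\mathcal L\Ric=\Ric$.

\begin{theorem}\label{thm:rate}
Assume \textup{(A1)} and \textup{(A2)}, and suppose that every asymptotic shrinker has $p=1$. Then $f$ has a critical point, $-f/r\to1$ at infinity, and there are $\delta,C>0$ such that, for large $r$ and $s$,
$$R\leq Cr^{-\delta},\qquad \operatorname{diam}_g\{f=-s\}\leq Cs^{1-\delta/2}.$$
Suppose further that, on every asymptotic shrinker, the eigenvalue $1$ of $\mathcal L$ is simple and all other eigenvalues are at most a fixed $\lambda\in[\frac12,1)$. Then every $\delta\in(0,\frac1\lambda-1)$ is admissible.
\end{theorem}

For round cylinders $\lambda=\frac12$, so every $\delta<1$ is admissible, and the Bryant soliton shows that no $\delta>1$ is. In the setting of \cite{HS26}, the set $\Gamma$ meets every level set. Thus $R(x)d(x,\Gamma)=O(r^{-1/2+\eps})$ for every $\eps>0$, which contains \eqref{eq:HS}.

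The soliton equation plays only a small part in the proof of (1) and (2). Recall that a $\kappa$-solution is a complete, nonflat, $\kappa$-noncollapsed ancient flow with bounded nonnegative curvature operator.

\begin{theorem}\label{thm:kappa}
Parts \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main} hold for every noncompact, simply connected $\kappa$-solution with $\Ric>0$.
\end{theorem}

\begin{remark}
We do not prove that $\cC$ is simplicial, or that $m=p$. For $m\geq2$ we obtain the limit \eqref{eq:formula} but no rate. We do not claim that $\frac1\lambda-1$ is optimal for $\lambda>\frac12$. In the cases treated in \cite{Den26,Xia26}, the logarithmic bounds proved there are sharper than Theorem~\ref{thm:rate}.
\end{remark}

\subsection{Outline of the paper}
The idea is to attach to each direction of the cone a solution of the heat equation whose Hessian decays like $1/|t|$ as $t\to-\infty$. These Hessians solve the Lichnerowicz heat equation. On a shrinker, the solutions with this decay form a space of dimension $p$.

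Section~\ref{sec:prelim} collects preliminaries. In Section~\ref{sec:top} we show by a min-max argument that asymptotic shrinkers are simply connected. This complements Bamler's theorem \cite{Bam21} that their fundamental groups surject onto $\pi_1(M)$. Section~\ref{sec:Lich} contains estimates for the Lichnerowicz equation that use neither uniqueness of the shrinker nor a spectral gap. In Section~\ref{sec:segments} we show that a long minimizing segment produces an almost linear function. Section~\ref{sec:main} counts these functions, and Section~\ref{sec:scalar} treats the scalar curvature.

Several ideas have precedents. Wings were first excluded for mean curvature flow in \cite{CHH24}. The closest earlier work is \cite{LQSW26}. In dimension four, it uses the quantity $R-2\lambda_{\max}(\Ric)$ in weighted estimates for the Lichnerowicz equation, and it subtracts a multiple of $\Ric$ from the Hessian of a solution of the heat equation. Both devices appear below. Preservation of convexity is taken from \cite{Ni04}, the vector heat equation from \cite{Bre20}, and the counting scheme from the theory of harmonic functions of polynomial growth \cite{CM97}.

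\section{Preliminaries}\label{sec:prelim}
Until the end of Section~\ref{sec:main}, $(M^n,g(t))_{t\leq0}$ is a complete, noncompact, simply connected, $\kappa$-noncollapsed ancient Ricci flow with $\sec\geq0$, $\Ric>0$ and $R\leq1$. We also assume that Hamilton's Harnack expression
\begin{align*}
\mathcal H(X,Y)={}&2(\p_t\Ric)(Y,Y)+2|\Ric(Y)|^2-\nabla^2R(Y,Y)\\
&+4(\nabla_Y\Ric)(X,Y)-4(\nabla_X\Ric)(Y,Y)+2R(X,Y,Y,X)
\end{align*}
is nonnegative. The flows of Theorem~\ref{thm:kappa} have these properties after scaling, by \cite{Ham93}. So do the solitons of Theorem~\ref{thm:main}. Indeed, the soliton identities give $\mathcal H=2R(X-\nabla f,Y,Y,X-\nabla f)$, and the soul of $M$ is a point because $f$ is strictly concave on it.

We write $d_\tau$ and $B_\tau$ for distances and balls of $g(-\tau)$. Let $\ell(x,\tau)$ be the reduced distance and $\nu_\tau$ the conjugate heat kernel measure, both based at $(o,0)$. Put $d\mu_\tau=(4\pi\tau)^{-n/2}e^{-\ell}dV_{g(-\tau)}$.

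The following facts are from \cite[Sections 7, 9 and 11]{Per02}; see also \cite[Chapter 9]{MT07}. Their proofs need only bounded nonnegative sectional curvature, noncollapsing and the trace of $\mathcal H\geq0$; see \cite[Appendix A]{CMZ25}.

\begin{lemma}\label{lem:Per}
The following hold, with constants independent of the base point.
\begin{enumerate}[(i)]
\item Almost everywhere, $2\p_\tau\ell+|\nabla\ell|^2=R-\ell/\tau$ and $|\nabla\ell|^2+R\leq3\ell/\tau$. In particular, $|\p_\tau\ell|\leq2\ell/\tau$.
\item There is a point $o_\tau$ with $\ell(o_\tau,\tau)\leq n/2$, and
$$C^{-1}d_\tau(x,o_\tau)^2/\tau-C\leq\ell(x,\tau)\leq C\big(1+d_\tau(x,o_\tau)^2/\tau\big).$$
\item $\mu_\tau$ is a subsolution of the conjugate heat equation, $\mu_\tau\leq\nu_\tau$, and $\int\ell\,d\nu_\tau\leq n/2$.
\item If $\rho_i\to\infty$, a subsequence of $(M,\rho_i^{-2}g(\rho_i^2t),o_{\rho_i^2})_{t<0}$ converges smoothly to a nonflat shrinker. The reduced distance converges locally uniformly, and in the limit $\Ric+\nabla^2\ell=g/2\tau$ and $R+|\nabla\ell|^2=\ell/\tau$.
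\end{enumerate}
\end{lemma}

The flows in (iv) are the \emph{blow-downs at scale} $\rho_i$, and their limits are the asymptotic shrinkers. Lipschitz functions are blown down by dividing by $\rho_i$ and subtracting constants. By (ii) and volume comparison, $\int e^{-b\ell}dV\leq C_b\tau^{n/2}$ for every $b>0$. By (i), near $(x,-\tau)$ the flow has bounded geometry at the \emph{local scale} $c\sqrt{\tau/(1+\ell)}$, and $\ell$ has bounded oscillation at that scale.

Let $\Box=\p_t-\Delta$, acting on tensors in Uhlenbeck's frames. A function with $\Box u=0$ is \emph{caloric}, and it satisfies $\Box|\nabla u|^2=-2|\nabla^2u|^2$. By a \emph{solution} we mean a symmetric $2$-tensor satisfying the Lichnerowicz equation
$$\Box h=2\Rm(h),\qquad \Rm(h)(e,e)=\sum_jR(e,e_j,e_j,e)\,h_j.$$
Here $h$ has orthonormal eigenvectors $e_j$ and eigenvalues $h_j$. Examples are $\Ric$, $g+2(t-t_0)\Ric$, the Hessian of a caloric function, and the Lie derivative $\mathcal L_Zg$ when $\Box Z=0$ \cite{Bre20}. Let $\lambda_{\max}$ be the largest Ricci eigenvalue. Since $\sec\geq0$,
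\begin{equation}\label{eq:basic}
\Box\tr h=2\langle\Ric,h\rangle,\qquad \Box|h|\leq(R-\Theta)|h|,\qquad \Theta:=R-2\lambda_{\max}\geq0.
\end{equation}
Also $\Rm(h)\geq0$ whenever $h\geq0$. So bounded solutions preserve order, and the kernel of a nonnegative solution is parallel \cite{Ham86}. If a Lipschitz caloric function satisfies $\nabla^2u\geq-ag$ at time $t_0$, then $\nabla^2u\geq-a(g+2(t-t_0)\Ric)$ at later times. For nonsmooth initial data this follows by smoothing \cite{GW79,Ni04}.

For a point $(x,-S)$ and $T>S$, let $x^T$ denote the point of Lemma~\ref{lem:Per}(ii) at time $-T$ for the base point $(x,-S)$. We put $o_0=o$.

\begin{lemma}\label{lem:center}
For $0\leq S<T$ the following hold.
\begin{enumerate}[(a)]
\item The conjugate heat kernel of $(x,-S)$ has second moment at most $CT$ about $x^T$ at time $-T$. Hence $|u(x,-S)-u(x^T,-T)|\leq C\sqrt T$ for every $1$-Lipschitz caloric function $u$.
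\item $|d_T(x^T,y^T)-d_S(x,y)|\leq C\sqrt T$.
\item $d_T(x^T,o_T)\leq d_S(x,o_S)+C\sqrt T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from Lemma~\ref{lem:Per}(ii) and (iii). Applying (a) to the caloric extensions of $d_T(\cdot,y^T)$ and $d_T(\cdot,o_T)$ gives the upper bound in (b), and (c). Since $\Ric\geq0$, the Cauchy--Schwarz inequality shows that the minimizing $\mathcal L$-geodesic from $x$ to $x^T$ has $g(-S)$-length at most $\sqrt{2nT}$. As $d_T\geq d_S$, the lower bound in (b) follows.
\end{proof}

The next lemma excludes cigars from the regions of high curvature.

\begin{lemma}\label{lem:key}
For every $\eta>0$ there are $A,c>0$, independent of the base point, such that $\Theta\geq cR$ wherever $\ell\geq A$ and $R\geq\eta\ell/\tau$.
\end{lemma}
\begin{proof}
Otherwise there are points with $\ell_i\to\infty$, $R\geq\eta\ell_i/\tau_i$ and $\Theta/R\to0$. Rescale by $\ell_i/\tau_i$ about them. By Lemma~\ref{lem:Per}(i), a subsequence converges to an \emph{eternal} noncollapsed flow with $\sec\geq0$ and $R\leq3$. At its base point, $R>0$ and the nonnegative tensor $G=\frac R2g-\Ric$ has a null vector $e_1$.

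Complete $e_1$ to an orthonormal Ricci eigenbasis, with eigenvalues $\lambda_j$ and sectional curvatures $K_{ij}$. Then $K_{ij}=0$ for $i,j\geq2$. Hence $\lambda_j=K_{1j}$ for $j\geq2$, and $\lambda_1=\sum_{j\geq2}\lambda_j$. Therefore
$$0\geq(\Box G)(e_1,e_1)=\Big(\sum_{j\geq2}\lambda_j\Big)^2-\sum_{j\geq2}\lambda_j^2,$$
so $\Ric$ has rank two at the base point. By the strong maximum principle, the universal cover at earlier times is the product of $\R^{n-2}$ and a two-dimensional $\kappa$-solution. The latter is a shrinking round sphere \cite[11.3]{Per02}. The limit thus becomes singular in finite time, a contradiction.
\end{proof}

\section{Structure of the asymptotic shrinkers}\label{sec:top}
In this section we prove part (1) of Theorems~\ref{thm:main} and \ref{thm:kappa}. By Munteanu and Wang \cite{MW17}, a nonflat shrinker with $\sec\geq0$ is covered by $N\times\R^k$, where $N$ is a compact simply connected shrinker with $\Ric>0$. Here $k\geq1$ because $M$ is noncompact. By the de Rham theorem, it remains to prove the following.

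\begin{theorem}\label{thm:sc}
Every asymptotic shrinker is simply connected.
\end{theorem}
\begin{proof}
\textbf{Step 1.} By Lemma~\ref{lem:Hess} and Lemma~\ref{lem:Per}(i),
\begin{equation}\label{eq:two}
\nabla^2\ell\leq-\Ric+\frac{C\sqrt{1+\ell}}{\tau}\,g,\qquad \p_\tau\ell\leq\frac12\Big(R-\frac\ell\tau\Big).
\end{equation}
The third largest Ricci eigenvalue is at least $\Theta/(n-2)$. So Lemma~\ref{lem:key} gives $A\geq10n$ such that, wherever $\ell\geq A$, one of the following holds:
\begin{enumerate}[(a)]
\item the first right-hand side in \eqref{eq:two} has three eigenvalues below $-1/\tau$;
\item $R<\ell/6\tau$, so that the second right-hand side is below $-5\ell/12\tau$.
\end{enumerate}

\textbf{Step 2.} Consider an asymptotic shrinker at $\tau=1$. At a critical point of $\ell$ we have $R=\ell$ and $\nabla^2\ell=g/2-\Ric$. Since $\lambda_{\max}\leq R/2$, this Hessian has two negative eigenvalues if $\ell\geq n$. By Morse theory, every loop in $\{\ell\leq b\}$ can be deformed within $\{\ell<b+1\}$ into $\{\ell<n+1\}$.

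By Lemma~\ref{lem:Per}(iv), there is therefore $\tau_0$ with the following property on $M$. For $\tau\geq\tau_0$, every loop in $\{\ell(\cdot,\tau)\leq8n\}$ can be deformed within $\{\ell(\cdot,\tau)\leq9n\}$ into $\{\ell(\cdot,\tau)\leq2n\}$.

\textbf{Step 3.} Let $\tau_1>\tau_0$, and let $\omega$ be a loop in $\{\ell(\cdot,\tau_1)\leq2n\}$. When $\tau$ is halved, $\ell$ grows by a factor of at most $4$. So Step 2 gives loops $\omega_\tau\subset\{\ell(\cdot,\tau)\leq8n\}$ for $\tau\in[\tau_0,\tau_1]$, with $\omega_{\tau_1}=\omega$. They are piecewise constant in $\tau$, and they jump by homotopies within $\{\ell\leq9n\}$. Since $M$ is simply connected, $\omega_{\tau_0}$ contracts in $\{\ell(\cdot,\tau_0)<B\}$, where $B>2A$ does not depend on $\tau_1$ or $\omega$.

Work on the compact set $\{\ell\leq2B,\ \tau_0\leq\tau\leq\tau_1\}$. Riemannian convolution \cite{GW79}, followed by mollification in $\tau$, approximates $\ell$ uniformly by a smooth function $\psi$. Its derivatives obey the bounds \eqref{eq:two} up to arbitrarily small errors. After a small perturbation, $\psi(\cdot,\tau)$ is a Morse function with distinct critical values for all but finitely many $\tau$ \cite{Cer70}.

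Let $c(\tau)$ be the infimum of the numbers $c\geq2A$ such that $\omega_\tau$ contracts in $\{\psi(\cdot,\tau)<c\}$. This function is continuous. Only cells of dimension two kill loops. So whenever $\tau$ is generic and $c(\tau)>2A$, the number $c(\tau)$ is the value of $\psi$ at a critical point of index two, and $c'=\p_\tau\psi$ at that point. Alternative (a) is impossible there, so $c'\leq-c/3\tau$. It follows that
$$c(\tau_1)\leq\max\big(2A,(B+1)(\tau_0/\tau_1)^{1/3}\big).$$
Thus, for large $\tau_1$, every loop in $\{\ell(\cdot,\tau_1)\leq2n\}$ contracts in $\{\ell(\cdot,\tau_1)\leq2A+1\}$. Passing to a limit and using Step 2 proves the theorem.
\end{proof}

From now on an asymptotic shrinker is written $N\times\R^k$, with $N=N_1\times\dots\times N_p$ and $\ell=\ell_N+|y|^2/4\tau$.

\section{Estimates for the Lichnerowicz equation}\label{sec:Lich}
We keep the assumptions of Section~\ref{sec:prelim}. The main result of this section is Proposition~\ref{prop:growth}. It says that a solution can grow forward in time only through its components along $N$. We first show that the region where $\ell$ is large has little influence. Put $\Lambda_0=2^{17}$.

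\begin{lemma}\label{lem:tail}
There is $\beta_0\in(0,\frac1{20}]$ such that the following holds for $0<\beta\leq\beta_0$ and for every base point. If $h$ is a bounded solution with $|h|\leq e^{\beta\ell}$ at $\tau=T$, then
$$|h|\leq C_\beta e^{5\beta\ell}\quad\text{for }\tau\in[T/\Lambda_0,T],\qquad |h|\leq C_\beta e^{\beta\ell/2}\quad\text{for }\tau\in[T/\Lambda_0^2,T/\Lambda_0].$$
\end{lemma}
\begin{proof}
Put $\theta=4\beta$, $a=1+\theta$, $b=\theta(\tau/T)^{1/4}$ and $E=\int|h|^ae^{-b\ell}dV$. For $\tau\in[T/\Lambda_0^2,T]$ we have $2^{-9}\theta\leq b\leq\theta$. By \eqref{eq:basic}, integration by parts and Lemma~\ref{lem:Per}(i),
\begin{align*}
\frac{dE}{dt}&\leq\int\Big(\frac{ab^2}{4\theta}|\nabla\ell|^2+\theta R-a\Theta+b\,\p_\tau\ell+\frac{b\ell}{4\tau}\Big)|h|^ae^{-b\ell}dV\\
&\leq\int\Big(\frac32\theta R-\Theta-\frac{b\ell}{4\tau}\Big)|h|^ae^{-b\ell}dV.
\end{align*}
Apply Lemma~\ref{lem:key} with $\eta=2^{-12}$, and require $6\beta_0\leq c$. The last bracket is then nonpositive where $R\leq\eta\ell/\tau$ or $\ell\geq A$. Elsewhere it is at most $C/\tau$. Hence $E(\tau)\leq CE(T)\leq CT^{n/2}$.

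The mean value inequality for subsolutions, applied at the local scale, gives
$$|h|^a\leq C(1+\ell)^{n/2}e^{b_*\ell},$$
where $b_*$ is the maximum of $b$ on $[\tau,\min(2\tau,T)]$. Near $\tau=T$ the initial bound must be added. Always $b_*\leq4\beta$, and $b_*\leq\beta/4$ when $\tau\leq T/\Lambda_0$. Both claims follow.
\end{proof}

Fix $\beta=\beta_0/C_1$, where the constant $C_1\geq1$ is specified in the next proof, and define
$$\|h\|_\tau=\sup_M e^{-\beta\ell(\cdot,\tau)}|h(\cdot,-\tau)|.$$
Note that $\|\Ric\|_\tau\leq C/\tau$.

\begin{proposition}\label{prop:est}
Let $h$ be a bounded solution on $[-T,0]$. For $\tau\leq T/\Lambda_0$,
\begin{align}
\|h\|_\tau&\leq C(T/\tau)\|h\|_T,\label{eq:A}\\
\|h\|_\tau&\leq C\|h\|_T+C\sup_{\tau\leq s\leq T}\int|h|\,d\mu_s.\label{eq:B}
\end{align}
If $T\geq2S$ and $d_S(x,o_S)\leq4\sqrt T$, then
\begin{equation}\label{eq:C}
\pm h(x,-S)\leq C\|h\|_T\,(g+T\Ric).
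\end{equation}
\end{proposition}
\begin{proof}
Choose times $T=\tau_0>\tau_1>\cdots$, ending at $\tau$, with consecutive ratios in $[\Lambda_0,\Lambda_0^2]$. By Lemma~\ref{lem:tail} there is $A$ such that every bounded solution satisfies, at time $-\tau_{j+1}$,
$$|h|\leq\tfrac12\|h\|_{\tau_j}e^{\beta\ell}\ \text{ on }\{\ell>A\},\qquad |h|\leq C\|h\|_{\tau_j}\ \text{ on }\{\ell\leq A\}.$$
On $\{\ell\leq A\}$, the $L^1$ mean value inequality also bounds $|h|$ by $C\sup_{\tau_{j+1}\leq s\leq2\tau_{j+1}}\int|h|\,d\mu_s$. Iterating gives \eqref{eq:B}.

Next, at each time $-\tau_j$ with $j\geq1$, split off the part of the solution supported in $\{\ell\leq A\}$ and let it evolve separately. By order preservation, the $j$th part lies between $\pm C2^{-j}\|h\|_T(g+2T\Ric)$ from then on. The remainder at $\tau_j$ has norm at most $2^{-j}\|h\|_T$. This proves \eqref{eq:A}.

Now continue the splitting with $\tau_j\to0$. The remainders are uniformly bounded and $\int\ell\,d\nu_\tau\leq n/2$, so their contribution at the base point tends to zero. This proves \eqref{eq:C} at the base point. The argument works for every base point and every exponent up to $\beta_0$. By Lemmas~\ref{lem:Per}(ii) and \ref{lem:center}(c), the reduced distance $\ell_x$ based at $(x,-S)$ satisfies $\ell\leq C_1\ell_x+C$ at time $-T$. This gives \eqref{eq:C} in general.
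\end{proof}

\begin{remark}\label{rem:conv}
Let $h_i$ be bounded solutions with $\|h_i\|_{T_i}\leq1$, where $T_i\to\infty$. Along a subsequence of blow-downs at scale $\sqrt{T_i}$, they converge smoothly for $\tau<1$ to a solution on an asymptotic shrinker. Its initial value is the weak limit of the initial values. By Lemma~\ref{lem:tail}, the integrals against $\mu_\tau$ used below converge, and so do the norms $\|h_i\|_\tau$ for $\tau\leq1/\Lambda_0$.
\end{remark}

For a bounded symmetric tensor $D$ at time $-\tau$, let $\cK_\tau(D)$ be the trace at $(o,0)$ of the solution with initial value $D$. This is a positive linear functional. Interior estimates on $[-1,0]$ give
\begin{equation}\label{eq:KLip}
|\cK_\tau(\nabla^2u)|\leq C\operatorname{Lip}(u)\qquad\text{for }\tau\geq1.
\end{equation}
The next lemma shows that a nonnegative tensor with a definite component along $N$ grows almost linearly.

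\begin{lemma}\label{lem:K}
Given $\eps,\eta>0$, the following holds for all large $\tau$. If $0\leq D\leq g$ and $\int\langle\tau\Ric,D\rangle\,d\mu_\tau\geq\eta$, then $\cK_\tau(D)\geq\tau^{1-\eps}$.
\end{lemma}
\begin{proof}
For a solution $h\geq0$, put
$$I(\tau)=\int\tr h\,d\mu_\tau,\qquad Q(\tau)=\int\langle\tau\Ric,h\rangle\,d\mu_\tau.$$
By \eqref{eq:basic} and Lemma~\ref{lem:Per}(iii), $I$ is nonincreasing and $I\leq\tr h(o,0)$. On a shrinker, $\tau I'=-2Q$. Also $\tau Q$ is constant there, because $\mathcal L$ is self-adjoint and $\mathcal L\Ric=\Ric$.

Fix $\Lambda\geq\max(\Lambda_0,1/\eta)$. By these identities and Remark~\ref{rem:conv}, there is $\tau_0$ such that, if $\tau\geq\tau_0$ and $Q(\tau)\geq\eta\|h\|_\tau$, then
$$Q(\tau/\Lambda)\geq\tfrac12\Lambda Q(\tau),\qquad I(\tau/\Lambda)\leq I(\tau)+3Q(\tau/\Lambda).$$
In that case $I(\tau)\leq C\|h\|_\tau\leq2CQ(\tau/\Lambda)$. So \eqref{eq:B} gives $Q(\tau/\Lambda)\geq\eta_0\|h\|_{\tau/\Lambda}$, where $\eta_0>0$ is independent of $\eta$ and $\Lambda$.

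We may assume $\eta\leq\eta_0$. Start from $D$ and iterate until a time $\tau_*\leq\tau_0$ is reached. Since $R\leq1$,
$$\cK_\tau(D)\geq I(\tau_*)\geq Q(\tau_*)/\tau_0\geq c\,\tau^{1-\log2/\log\Lambda}.$$
It remains to take $\Lambda$ large.
\end{proof}

\begin{proposition}\label{prop:growth}
For each $\eps\in(0,\frac14]$ there are $C$ and $\tau_0$ with the following property. Let $h$ be a bounded solution on $[-T,0]$, and let $\theta(s)=Ps^{-1+\eps}$ with $P>0$. Suppose that there are tensors $D_s\geq0$, for $1\leq s\leq T$, such that
$$\pm h(\cdot,-s)\leq\theta(s)(g+D_s),\qquad \int_\tau^{2\tau}\cK_s(D_s)\,ds\leq4\tau^{2-\eps}\quad(1\leq\tau\leq T/2).$$
Then
$$\|h\|_\tau\leq C(T/\tau)^\eps\|h\|_T+CP\tau^{-1+\eps}\qquad\text{for }\tau_0\leq\tau\leq T/\Lambda_0.$$
\end{proposition}
\begin{proof}
We claim that there are $\Lambda$, $A$ and $\tau_0$ such that
$$\|h\|_\tau\leq\max\big(\Lambda^\eps\|h\|_{\Lambda\tau},A\theta(\tau)\big)\qquad\text{for }\tau_0\leq\tau\leq T/\Lambda.$$
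Iterating this, and using \eqref{eq:A} for the last step, gives the proposition.

Fix a large $\Lambda$ and suppose that the claim fails. After normalizing, we get $\tau_i\to\infty$ and solutions $h_i$ with
$$\|h_i\|_{\tau_i}=1,\qquad\|h_i\|_{\Lambda\tau_i}\leq\Lambda^{-\eps},\qquad\theta_i(\tau_i)\to0.$$
Let $h$ be their limit on a shrinker $N\times\R^k$, at scale $\sqrt{\tau_i}$.

Let $\Pi_s$ be the spectral projection of $D_s$ onto the eigenvalues above $1$, so that $\Pi_s\leq D_s$. Fix $\eta>0$ and apply Lemma~\ref{lem:K} with $\eps/2$. It shows that the times $s\in[\tau_i,\Lambda\tau_i]$ with $\int\langle s\Ric,\Pi_s\rangle\,d\mu_s\geq\eta$ form a set of measure $o(\tau_i)$. So $s\Ric\,\Pi_s\to0$ locally in measure. On the kernel of $\Pi_s$, the form $h_i$ is bounded by $2\theta_i\to0$. Hence $h$ vanishes on $TN\times TN$ for $1<s<\Lambda$.

It follows that $\Rm(h)=0$, so $|h|$ is a subsolution of the heat equation. Therefore $\int|h|\,d\mu_s\leq C\Lambda^{-\eps}$ for $1\leq s<\Lambda$. Now \eqref{eq:B} gives $1\leq C\Lambda^{-\eps}$ with $C$ independent of $\Lambda$, which is false for large $\Lambda$.
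\end{proof}

\section{Linear functions from long segments}\label{sec:segments}
The main result of this section is Corollary~\ref{cor:linear}. We begin by embedding $M$, at large scales, in the flat factor of an asymptotic shrinker. We often omit the index of a sequence.

\begin{lemma}\label{lem:Y}
Suppose that the blow-downs at scale $\rho_i\to\infty$ converge to $N\times\R^k$. There are uniformly Lipschitz caloric maps $Y_i:M\times[-\Lambda_i\rho_i^2,0]\to\R^k$, with $\Lambda_i\to\infty$, such that $Y_i/\rho_i$ converges to the projection onto $\R^k$. If $S=o(\rho^2)$ and $A$ is fixed, then $Y(o_S,-S)=o(\rho)$ and
$$|Y(x,-S)-Y(x',-S)|=d_S(x,x')+o(\rho)\qquad\text{uniformly for }x,x'\in B_S(o_S,A\rho).$$
\end{lemma}
\begin{proof}
Cut off the coordinate functions outside a large ball at an early time, transplant them to $M$, and solve the heat equation. A diagonal argument gives $Y_i$.

Let $T=\theta\rho^2$ with $\theta>0$ fixed. By Lemma~\ref{lem:center}, passing from $(x,-S)$ to $(x^T,-T)$ changes both distances and $Y$ by $O(\sqrt T)$. The points $x^T$ lie in the region of convergence, and the factor $N$ has diameter $O(\sqrt T)$ at time $-T$. So both claims hold with error $O(\sqrt\theta\rho)+o(\rho)$. Let $\theta\to0$.
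\end{proof}

\begin{corollary}\label{cor:cone}
The asymptotic cone is isometric to a closed convex cone $\cC\subset\R^m$ with nonempty interior and no line. Every asymptotic shrinker has $k\geq m$.
\end{corollary}
\begin{proof}
Take $S=0$ in Lemma~\ref{lem:Y}. In the limit we obtain an isometric embedding of the cone in $\R^k$. Its image is a convex cone, since segments go to segments and rays go to rays. A line in the cone would give a line in $M$ by Toponogov's theorem, contradicting $\Ric>0$.
\end{proof}

For $L>0$, let $\phi_L(s)=s$ for $s\geq L/4$ and $\phi_L(s)=2s^2/L+L/8$ for $s\leq L/4$. Since $\sec\geq0$, the function $-\phi_L(d(z,\cdot))$ is $1$-Lipschitz with Hessian at least $-4g/L$.

We would like such a function to be almost linear near $o_S$. The difficulty is that $o_S$ is an endpoint of the segments we use, so the cut locus of $z$ might pass through it. The next proposition shows that this has no effect in the limit.

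\begin{proposition}\label{prop:linear}
Let $0<\gamma<\gamma_1\leq\frac12$ and $S_i\to\infty$, and suppose that the blow-downs at scale $\sqrt{S_i}$ converge. Let $\sigma_i$ be unit-speed minimizing $g(-S_i)$-geodesics from $o_{S_i}$, of length $L_i=S_i^{1/2+\gamma_1}$, whose initial vectors converge to $v_*$. Put $q_i=\sigma_i(S_i^{1/2+\gamma})$. Then $v_*\in\R^k$, and the blow-downs of $-d_{S_i}(q_i,\cdot)$ converge to $\langle v_*,\cdot\rangle$.
\end{proposition}
\begin{proof}
The $\sigma_i$ converge to a ray, so $v_*\in\R^k$. Fix $A$, and let $\alpha$ be any minimizing geodesic from a point of $B_S(o_S,A\sqrt S)$ to $q$. It suffices to show that $\alpha'(0)\to v_*$ along a subsequence.

Put $c=\gamma_1-\gamma$, choose an integer $J\geq4\gamma/c$, and let $\rho_j=S^{1/2+\gamma j/J}$ for $0\leq j\leq J$. Pass to a subsequence along which the blow-downs converge at each of these scales. For $j\geq1$, the maps of Lemma~\ref{lem:Y} send $\alpha$ and $\sigma$, in the limit, to straight segments from the origin. Call their directions $v_j(\alpha)$ and $v_j(\sigma)$. For $j=0$, let these symbols denote the limits of the initial vectors.

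Both geodesics pass through $q$, so $v_J(\alpha)=v_J(\sigma)$. We argue by downward induction. Assume that $v_j(\alpha)=v_j(\sigma)=v$ for some $j\geq1$. Write $\rho=\rho_j$, $\rho'=\rho_{j-1}$ and $y=\langle Y,v\rangle$. Fix a small $\delta>0$ and let $T=\Lambda\rho^2$, where $\Lambda$ will be large in terms of $\delta$. Constants written $C_\delta$ do not depend on $\Lambda$.

\textbf{Step 1: a vector field close to $\nabla y$.} Let $z=\sigma(L)$, and let $w$ be the caloric extension of $-\phi_L(d_{2T}(z^{2T},\cdot))$ from time $-2T$. At time $-T$,
$$\nabla^2w\geq-\frac4L(g+2T\Ric).$$
Since $\rho=o(L)$, the blow-down of $w(\cdot,-T)$ at scale $\rho$ subconverges to a convex $1$-Lipschitz function $w_\infty$. Being convex, it is constant along $N$. Lemma~\ref{lem:center}(a) and (b), applied to the points $\sigma(s\rho)$, give
$$|w_\infty(sv)-w_\infty(0)-s|\leq C\sqrt\Lambda\qquad\text{for all }s\geq0.$$
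Convexity gives $\langle\nabla w_\infty(x),x\rangle\geq w_\infty(x)-w_\infty(0)$. So there is $s_\delta$, independent of $\Lambda$, such that $|\nabla w_\infty-v|\leq\delta$ on the ball of radius $\sqrt\Lambda$ about $s_\delta\sqrt\Lambda\,v$.

Choose a smooth $\chi_0\geq0$, supported in the unit ball about $s_\delta v$, whose Euclidean heat evolution after unit time equals $1$ at the origin. Transplant $\chi_0(\cdot/\sqrt\Lambda)$ to a compactly supported function $\chi$ on $M$. Let $Z$ be the bounded solution of $\Box Z=0$ with $Z=\chi\nabla w$ at time $-T$. Then $|Z|\leq C_\delta$.

In the limit, $Z$ solves the Euclidean heat equation. Hence $|Z-v|\leq\frac32\delta$ on any given compact set at rescaled time $-1$, once $\Lambda$ is large. The functions $|Z-\nabla y|$ and $|\nabla y|$ are bounded subsolutions of the heat equation. By Lemma~\ref{lem:center}(a) and (c), for large $\Lambda$ and then large $i$,
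\begin{equation}\label{eq:Zy}
|Z-\nabla y|\leq2\delta,\qquad|Z|\leq1+3\delta\qquad\text{on }\{(x,-\tau):\tau\leq\rho^2/4,\ d_\tau(x,o_\tau)\leq\rho\}.
\end{equation}

\textbf{Step 2: $Z$ is almost a Killing field.} At time $-T$, the values of $w$ on the support of $\chi$ lie in an interval of length $C_\delta\sqrt T$. Choose a convex function $\psi$ with $0\leq\psi'\leq C_\delta\sqrt T$ and with $\psi''\geq1$ on that interval. At time $-T$,
$$Z\otimes Z\leq C_\delta\nabla^2\psi(w)+C_\delta\frac{\sqrt T}{L}(g+2T\Ric).$$
By \eqref{eq:KLip}, and since $\rho/L\leq S^{-c}$,
$$\cK_T(Z\otimes Z)\leq C_\delta(\sqrt T+T^{3/2}/L)\leq C_{\delta,\Lambda}\,\rho^2S^{-c}=:P^2.$$

Let $D^0=\sum_a\nabla_aZ\otimes\nabla_aZ$. Since $\sec\geq0$, we have $(\Box-2\Rm)(Z\otimes Z)\leq-2D^0$. Duhamel's formula gives $\int_0^T\cK_s(D^0)\,ds\leq P^2$. The solution $h=\mathcal L_Zg$ satisfies $\pm h\leq\theta g+D^0/\theta$ for every $\theta>0$. Interior estimates for $w$ give $\|h\|_T\leq C_\delta/\sqrt T$.

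Apply Proposition~\ref{prop:growth} with $\eps=c/16$ and $D_s=D^0/\theta(s)^2$. Since $\rho/\rho'\leq S^{c/4}$ and $\rho\leq S$, it yields
\begin{equation}\label{eq:Kill}
\sqrt\tau\,\|h\|_\tau\leq C_\delta(\tau/T)^{1/4}+C_{\delta,\Lambda}S^{-c/8}\qquad\text{for }\rho'/4\leq\sqrt\tau\leq\rho.
\end{equation}

\textbf{Step 3: slopes.} Let $\zeta$ be $\alpha$ or $\sigma$. At time $-S$ we have $\langle Z,\zeta'\rangle'=\frac12h(\zeta',\zeta')$. Suppose that $(A+2)\sqrt S\leq s\leq\rho/4$. Since $\zeta$ minimizes on $[0,3s]$, the second variation formula gives $\int_s^{2s}\Ric(\zeta',\zeta')\leq2(n-1)/s$. By \eqref{eq:C}, applied from time $-s^2$,
$$\int_s^{2s}|h(\zeta',\zeta')|\leq Cs\|h\|_{s^2}.$$
If $j=1$, the remaining initial piece of $\zeta$ contributes at most $C_A\sqrt S\|h\|_S$, which tends to zero.

Sum over dyadic $s$ using \eqref{eq:Kill}. The oscillation of $\langle Z,\zeta'\rangle$ on $[\rho'/2,\rho/2]$, and on $[0,\rho/2]$ if $j=1$, is at most $C_\delta\Lambda^{-1/4}+o(1)$. This is less than $\delta$ for large $\Lambda$. By the induction hypothesis, $y$ increases by $\rho/2+o(\rho)$ along $\zeta|_{[0,\rho/2]}$. With \eqref{eq:Zy}, this gives
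\begin{equation}\label{eq:slope}
\langle Z,\zeta'\rangle\geq1-4\delta\qquad\text{on these intervals.}
\end{equation}

\textbf{Step 4: the next scale.} At scale $\rho'$, the fields $Z$ subconverge to a bounded ancient solution of $\Box Z=0$ on a shrinker. In self-similar variables this equation is generated by the nonpositive self-adjoint operator $\Delta-\nabla_{\nabla\ell}$. So the limit is parallel. It is therefore a constant vector $v'$ in the flat factor, and $|v'|\leq1+3\delta$ by \eqref{eq:Zy}.

If $j=1$, then \eqref{eq:slope} at the initial point gives $\langle v',v_0(\zeta)\rangle\geq1-4\delta$. If $j>1$, let $Y'$ be the map of Lemma~\ref{lem:Y} at scale $\rho'$. As in Step 1, $|Z-\nabla\langle Y',v'\rangle|\to0$ on $B_S(o_S,2\rho')$ at time $-S$. Integrating \eqref{eq:slope} over $[\rho'/2,\rho']$ gives $\langle v',v_{j-1}(\zeta)\rangle\geq1-4\delta$.

In both cases $|v_{j-1}(\alpha)-v_{j-1}(\sigma)|\leq C\sqrt\delta$. Since $\delta$ is arbitrary, the induction is complete.
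\end{proof}

\begin{corollary}\label{cor:linear}
In the situation of Proposition~\ref{prop:linear}, there are $1$-Lipschitz caloric functions $u_i$ on $[-S_i,0]$ whose blow-downs converge to $\langle v_*,\cdot\rangle$. For each $\eps\in(0,\frac14]$ they satisfy
\begin{equation}\label{eq:hess}
\|\nabla^2u\|_\tau\leq o(1)S^{-1/2}(S/\tau)^\eps+CS^{1/2-\gamma}\tau^{-1+\eps}\qquad\text{for }\tau_0(\eps)\leq\tau\leq S/(2\Lambda_0).
\end{equation}
\end{corollary}
\begin{proof}
Let $\rho=S^{1/2+\gamma}$, and let $u$ be the caloric extension of $-\phi_\rho(d_S(q,\cdot))$. Its blow-down converges to $\langle v_*,\cdot\rangle$ by Proposition~\ref{prop:linear}. At time $-S/2$, the tensor $\sqrt S\,\nabla^2u$ thus tends to zero locally, and interior estimates bound it by $C\sqrt{1+\ell}$.

Hence the nonnegative solution
$$h=\nabla^2u+\frac4\rho\big(g+2(t+S)\Ric\big)$$
satisfies $\|h\|_{S/2}=o(S^{-1/2})$. By \eqref{eq:KLip}, $\cK_s(h)=\tr h(o,0)\leq CS^{1/2-\gamma}=:P$. Apply Proposition~\ref{prop:growth} with $D_s=h/\theta(s)$. Finally, $\|h-\nabla^2u\|_\tau\leq CP/\tau$.
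\end{proof}

\section{Proof of the main result}\label{sec:main}
We now bound the dimension of the cone. For a Lipschitz caloric function $u$, put $\mathcal E(\tau)=\int|\nabla u|^2d\mu_\tau$. By Lemma~\ref{lem:Per}(iii),
\begin{equation}\label{eq:loss}
\mathcal E'(\tau)\leq2\int|\nabla^2u|^2d\mu_\tau\leq C\|\nabla^2u\|_\tau^2.
\end{equation}

\begin{lemma}\label{lem:nopar}
There is no sequence of uniformly Lipschitz caloric functions $u_i$ and times $\tau_i\geq1$ such that
$$\inf_i\mathcal E_i(\tau_i)>0,\qquad\|\nabla^2u_i\|_1+\int_1^{\tau_i}\|\nabla^2u_i\|_\tau^2\,d\tau\to0.$$
\end{lemma}
\begin{proof}
By \eqref{eq:loss}, $\mathcal E_i(1)$ would stay away from zero. A subsequence of $\nabla u_i(\cdot,-1)$ would then converge to a nonzero parallel field, contradicting $\Ric>0$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $l\geq1$. Suppose that for every $\gamma_1<\frac12$ there are $S_i\to\infty$ and $l$ minimizing $g(-S_i)$-geodesics from $o_{S_i}$, of length at least $S_i^{1/2+\gamma_1}$, whose initial vectors converge in a blow-down at scale $\sqrt{S_i}$ to linearly independent vectors. Then some asymptotic shrinker has $p\geq l$.
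\end{proposition}
\begin{proof}
Fix $\Lambda\geq\Lambda_0^2$, and let $\eps<1/100$ be small in terms of $\Lambda$. Corollary~\ref{cor:linear}, with $\gamma=\frac12-\eps$, gives functions $u^1,\dots,u^l$. For $a\in\R^l$ put
$$u_a=\sum_ja_ju^j,\qquad n_\tau(a)=\tau\|\nabla^2u_a\|_\tau.$$

Let $|a|=1$. By linear independence, $\mathcal E(S/(2\Lambda_0))\geq c>0$ for $u_a$. By \eqref{eq:hess}, the integral of $\|\nabla^2u_a\|^2_\tau$ over $[S^{5\eps},S/(2\Lambda_0)]$ tends to zero. So \eqref{eq:loss} gives $\mathcal E\geq c/2$ on that interval. We claim that, for large $S$,
\begin{equation}\label{eq:norms}
c'\leq n_\tau(a)\leq CS^{2\eps}\qquad\text{for }S^{6\eps}\leq\tau\leq S^{1/3},
\end{equation}
with $c'>0$ independent of $S$. The upper bound follows from \eqref{eq:hess}. If $n_\tau(a)\to0$ along some sequence, then \eqref{eq:A} gives $\|\nabla^2u_a\|_s\leq o(1)/s$ for $s\leq\tau/\Lambda_0$. This contradicts Lemma~\ref{lem:nopar}.

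Let $\mathcal B_\tau\subset\R^l$ be the unit ball of the norm $n_\tau$. The range in \eqref{eq:norms} contains at least $\log S/(5\log\Lambda)$ consecutive intervals of the form $[\tau,\Lambda\tau]$. Across all of them, $\log\operatorname{vol}\mathcal B_\tau$ decreases by at most $2l\eps\log S+C$. So one of the intervals satisfies
$$\operatorname{vol}\mathcal B_\tau\leq\Lambda^{11l\eps}\operatorname{vol}\mathcal B_{\Lambda\tau}\leq2\operatorname{vol}\mathcal B_{\Lambda\tau}.$$
By \eqref{eq:A}, $\mathcal B_{\Lambda\tau}\subset C\mathcal B_\tau$. Nested symmetric convex bodies of comparable volume are comparable. Hence $n_{\Lambda\tau}\leq C'n_\tau$, where $C'$ is independent of $\Lambda$.

Now let $\Lambda=\Lambda_j\to\infty$. We obtain $\tau_j\to\infty$ and $l$-dimensional spaces of solutions on which
$$\|h\|_{\Lambda_j\tau_j}\leq C'\Lambda_j^{-1}\|h\|_{\tau_j}.$$
By John's theorem, each space has a basis in which $\|\cdot\|_{\tau_j}$ is uniformly equivalent to the Euclidean norm. If $\|h\|_{\tau_j}=1$, then \eqref{eq:C} gives $\pm h\leq C(g/\Lambda_j+\tau_j\Ric)$ on regions that exhaust the blow-down at scale $\sqrt{\tau_j}$.

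By Remark~\ref{rem:conv}, the bases subconverge to $l$ linearly independent solutions on an asymptotic shrinker. These are defined for all $\tau>0$ and satisfy $\pm h\leq C\Ric$. Lemma~\ref{lem:Liou} gives $l\leq p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(2)} and Theorem~\ref{thm:kappa}]
Distances change by a bounded amount on each bounded time interval, so all time slices have the cone $\cC$ of Corollary~\ref{cor:cone}. Fix a countable dense subset of the link of $\cC$, and let $S_i\to\infty$. Represent each element of this subset by a $g(-S_i)$-ray from $o_{S_i}$. After passing to a subsequence, all the initial vectors converge to unit vectors in $\R^k$.

By Toponogov's theorem, the angle between two limit vectors is at least the distance between the corresponding points of the link. The link has dimension $m-1$. Counting separated sets shows that the limit vectors span a space of dimension at least $m$.

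Proposition~\ref{prop:count} now gives an asymptotic shrinker with $p\geq m$, and it has $k\geq m$ by Corollary~\ref{cor:cone}. Each $N_j$ has dimension at least two. Therefore $n\geq k+2p\geq3m$.
\end{proof}

\section{Scalar curvature at infinity}\label{sec:scalar}
We return to a soliton satisfying (A1) and (A2). Put $f_t=f\circ\Phi_t$. Then $F=t-f_t$ is caloric, with
$$\nabla^2F=\Ric,\qquad|\nabla F|^2=1-R.$$
By Lemma~\ref{lem:Per}(i), every blow-down of $F$ is a linear function with unit gradient.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(3)}]
Work at time zero, where $F=-f$. Embed $\cC$ in $\R^k$ as in Corollary~\ref{cor:cone}. By Lemma~\ref{lem:center}(a), used as in the proof of Lemma~\ref{lem:Y}, the function that $F$ induces on $\cC$ is $\langle\xi,\cdot\rangle$ for a unit vector $\xi\in\R^k$. Along the geodesic issuing from $x$ in the direction of $\nabla F(x)$, convexity gives $F\geq|\nabla F(x)|\,r-C_x$. Since $\sup|\nabla F|=1$, it follows that $\xi\in\cC$.

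For a unit vector $v\in\cC$, let
$$\varsigma=\sup_{w\in\cC\setminus\{v\}}\frac{\langle\xi,v-w\rangle_+}{|v-w|}.$$
This is the length of the projection of $-\xi$ onto $T_v\cC$, so $1-\varsigma^2=\dist(-\xi,T_v\cC)^2$. Convexity gives $F(x)-F(x')\leq|\nabla F(x)|\,d(x,x')$ for all $x,x'$. Hence $\liminf_{x\to v}|\nabla F|\geq\varsigma$.

Conversely, let $x_i\to v$ and $\eta>0$. The function $\langle\xi,\cdot\rangle+(\varsigma+\eta)|\cdot-v|$ has a strict minimum on $\cC$ at $v$. So a minimum point $x_i'$ of $F+(\varsigma+\eta)d(x_i,\cdot)$ on the closed ball $B(x_i,r(x_i)/2)$ satisfies $x_i'\to v$. It is an interior minimum, so $|\nabla F(x_i')|\leq\varsigma+\eta$. As $R=1-|\nabla F|^2$, this proves \eqref{eq:formula}.

If $m=1$, then $T_\xi\cC=\R$ and $R\to0$. Suppose that $m\geq2$. Since $\cC$ contains no line, $-\xi\notin\cC$. Take an interior point $w$ of $\cC$ that is not a multiple of $\xi$. The segment from $w$ to $-\xi$ leaves $\cC$ at a point $v\neq0$. If $-\xi\in T_v\cC$, then $-\xi-v\in T_v\cC$. But this vector is a negative multiple of the interior vector $w-v$, which is impossible at a boundary point. So the right-hand side of \eqref{eq:formula} is positive in the direction of $v$.
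\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
By Theorem~\ref{thm:main}, $\cC$ is the ray through $\xi$. Hence $-f/r\to1$, and $f$ attains its maximum. Let $W(S)$ be the largest $g(-S)$-distance from $o_S$ to a point of $\{f_{-S}=f(o)-S\}$. This set is mapped by the isometry $\Phi_{-S}$ onto $\{f=f(o)-S\}$. By Lemma~\ref{lem:Per}, $R\leq C(1+W^2/S)/S$ on it. So a bound
\begin{equation}\label{eq:W}
W(S)\leq S^{1/2+\gamma_1}\qquad\text{for all large }S,
\end{equation}
with $0<\gamma_1<\frac12$, gives both estimates with $\delta=1-2\gamma_1$.

Let $\sigma$ be a minimizing $g(-S)$-geodesic from $o_S$ whose length $L$ satisfies $L/\sqrt S\to\infty$. By Lemma~\ref{lem:Per}(i) on $[0,\sqrt S]$, and by the second variation formula on $[\sqrt S,L-\sqrt S]$,
$$\int_0^{L-\sqrt S}\Ric(\sigma',\sigma')\leq C/\sqrt S.$$
So the initial slope of $F$ along $\sigma$ equals its mean slope up to $o(1)$. For a ray, this slope tends to $1$. By Lemma~\ref{lem:center}(a), $f_{-S}(o_S)=f(o)-S+O(\sqrt S)$. So if \eqref{eq:W} fails along a sequence, the slope tends to $0$ for the segments realizing $W(S)$. Their limit direction is then orthogonal to that of the rays. If this happened for every $\gamma_1<\frac12$, Proposition~\ref{prop:count} would give an asymptotic shrinker with $p\geq2$. This proves the first assertion.

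For the second, let $\lambda'=\lambda+\eps<1$ with $\eps>0$ small.

\emph{Claim.} There are $\Lambda$ and $\tau_0$ such that, for $\tau\geq\tau_0$, every bounded solution with $\|h\|_{\Lambda\tau}>\Lambda^{\lambda'}\|h\|_{\Lambda^2\tau}$ satisfies
$$\|h\|_\tau>\Lambda^{\lambda'}\|h\|_{\Lambda\tau},\qquad\int\langle h,\Ric\rangle\,d\mu_\tau\neq0.$$

Fix a large $\Lambda$, and take counterexamples with $\tau_i\to\infty$ and $\|h_i\|_{\Lambda\tau_i}=1$. Write their limit at scale $\sqrt{\tau_i}$ as $b\Ric+h'$, with $h'$ orthogonal to $\Ric$. The asymptotic shrinkers form a compact family of nonflat spaces, so $\|\Ric\|_1$ and $\|\Ric\|_{L^2(\mu_1)}$ are uniformly comparable on them. Hence both terms have norm at most $C\Lambda^{-\lambda'}$ at $s=\Lambda^2/\Lambda_0$.

The spectral hypothesis bounds the growth of $h'$ in $L^2$. Applying \eqref{eq:B} to $h_i-b\tau_i\Ric$ then gives
$$\|h'\|_s\leq C(\Lambda^2/s)^\lambda\Lambda^{-\lambda'}\qquad\text{for }s=1,\Lambda.$$
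For large $\Lambda$, it follows that $\|b\Ric\|_\Lambda\geq\frac12$. Thus $b\neq0$ and $\|b\Ric+h'\|_1\geq\Lambda/2-C\Lambda^\lambda>\Lambda^{\lambda'}$. This contradiction proves the claim.

Now let $1-\frac1{2\lambda}<\gamma<\gamma_1<\frac12$, and suppose that \eqref{eq:W} fails along a sequence. Let $u$ be given by Corollary~\ref{cor:linear} for the segments realizing $W(S)$. Choose $a\in\R$, depending on $S$, so that
$$\tilde u=\frac{u+aF}{\sqrt{1+a^2}}\qquad\text{satisfies}\qquad\int\langle\nabla^2\tilde u,\Ric\rangle\,d\mu_{\tau_0}=0.$$
The function $\tilde u$ satisfies \eqref{eq:hess}. The limit gradients of $u$ and $F$ are orthonormal, so $\mathcal E(S/(2\Lambda_0))\geq c>0$ for $\tilde u$.

Put $\tau_2=S^{1-\gamma}$. For small $\eps$, \eqref{eq:hess} shows that the integral of $\|\nabla^2\tilde u\|^2_\tau$ over $[\tau_2,S/(2\Lambda_0)]$ tends to zero. It also gives $\|\nabla^2\tilde u\|_\tau\leq CS^{-1/2+\eps}$ for $\tau$ comparable to $\tau_2$.

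By the claim and the choice of $a$, the norm of $\nabla^2\tilde u$ at $\Lambda^j\tau_0$ is at most $\Lambda^{\lambda'}$ times its norm at $\Lambda^{j+1}\tau_0$, whenever $j\geq1$ and $\Lambda^{j+1}\tau_0\leq S/2$. With \eqref{eq:A}, this yields
$$\|\nabla^2\tilde u\|_\tau\leq C(\tau_2/\tau)^{\lambda'}S^{-1/2+\eps}\leq CS^{-c'}\tau^{-1/2}\qquad\text{for }1\leq\tau\leq\tau_2.$$
Here $c'>0$ for small $\eps$, because $\lambda(1-\gamma)<\frac12$. This contradicts Lemma~\ref{lem:nopar}. So \eqref{eq:W} holds for every $\gamma_1\in(1-\frac1{2\lambda},\frac12)$, which gives every $\delta\in(0,\frac1\lambda-1)$.
\end{proof}

\begin{remark}
On the cylinder $\sph^d\times\R^k$, the operator $\mathcal L$ acts on tensors $\varphi\,g_{\sph^d}$ as $\Delta-\nabla_{\nabla\ell}+1$. The first nonzero eigenvalue of the drift Laplacian is $-\frac12$. On the orthogonal complement of these tensors, $\mathcal L\leq0$. Hence $\lambda=\frac12$, as stated in the introduction.
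\end{remark}

\appendix
\section{Some auxiliary results}
\begin{lemma}\label{lem:Hess}
Under the assumptions of Section~\ref{sec:prelim}, $\nabla^2\ell\leq-\Ric+C\tau^{-1}\sqrt{1+\ell}\,g$ in the barrier sense.
\end{lemma}
\begin{proof}
Let $X$ be the velocity of a minimizing $\mathcal L$-geodesic ending at $(x,-\tau)$. Extend a unit vector $e$ along it by $\nabla_Xe=-\Ric(e)$. Insert the field $\varphi e$, with $\varphi(0)=0$ and $\varphi(\tau)=1$, into Perelman's second variation formula \cite[Section 7]{Per02}. Integrating the term containing $\varphi\varphi'$ by parts gives
$$\nabla^2\ell(e,e)\leq-\Ric(e,e)+\frac1{2\sqrt\tau}\int_0^\tau\Big(2\sqrt s\,\varphi'^2+\frac{\varphi^2}{\sqrt s}\Ric(e,e)-\sqrt s\,\varphi^2\mathcal H(X,e)\Big)ds.$$
Let $\varphi$ vanish up to $(1-\theta)\tau$ and be linear afterwards, where $\theta\leq\frac12$. On $[\tau/2,\tau]$, the reduced distance along the geodesic is at most $\sqrt2\,\ell(x,\tau)$, so $R\leq9\ell(x,\tau)/\tau$ there. Since $\mathcal H\geq0$, the integral term is at most $1/(\theta\tau)+C\theta\ell/\tau$. Take $\theta=\frac12(1+\ell)^{-1/2}$.
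\end{proof}

\begin{lemma}\label{lem:Liou}
Let $h$ be a solution on the shrinker $N_1\times\dots\times N_p\times\R^k$ that is defined for all $\tau>0$ and satisfies $\pm h\leq C\Ric$. Then $h$ is a linear combination of $\Ric_{N_1},\dots,\Ric_{N_p}$.
\end{lemma}
\begin{proof}
In self-similar variables the equation is $-\tau\p_\tau h=\mathcal Lh$, and $\mathcal L$ is self-adjoint with discrete spectrum. The bound $\|h\|_{L^2}\leq C/\tau$ holds for all $\tau>0$, which forces $\mathcal Lh=h$. Eigentensors are polynomial in the $\R^k$ variable and $h$ is bounded, so $h$ does not depend on that variable. Since $\pm h\leq C\Ric$, it is a tensor on $N$.

Each $\Ric_{N_j}$ is such an eigentensor. After subtracting a linear combination, we may assume that $h$ is orthogonal to all of them. Let $a$ be the least number with $h\leq a\Ric$ on $N$. The nonnegative solution $a\Ric-h$ has a nontrivial kernel. This kernel is parallel, so it contains some $TN_j$. Pairing with $\Ric_{N_j}$ gives $a=0$, so $h\leq0$. The same argument for $-h$ gives $h=0$.
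\end{proof}

\end{document}
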